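\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Cn}{\mathbb C^n}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Sk}{\mathfrak S}

\title[Prescribed products of Toeplitz operators]{Prescribed products of Toeplitz operators\\ on Fock and Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
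\subjclass[2020]{Primary 47B35, Secondary 30H20, 32A36}
\keywords{Toeplitz operators, Zero-product problem, Inverse spectral problem, Fock space, Bergman space}

\begin{document}
\begin{abstract}
Let $n\ge2$. We consider Toeplitz operators with smooth compactly supported symbols on the Fock space over $\Cn$, or on the Bergman space of any bounded domain in $\Cn$. We prove that they reproduce every finite family of compact operators with singular values $O(\exp(-\kappa k^{1/n}\log k))$, $\kappa$ large, up to unitary equivalence and a direct summand on which all products vanish. Hence every operator with this decay, augmented by a zero summand, is unitarily equivalent to a product of two Toeplitz operators, and every sequence of nonzero numbers with this decay is the nonzero spectrum of one. On the Fock space the rate is optimal up to the value of $\kappa$. For self-adjoint families the additional summand can be modelled on any matrices that Luecking's finite rank theorem does not exclude.
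\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\Cn$ be a domain, let $dV$ be Lebesgue measure, and let $\omega$ be a positive smooth function on $\Omega$ such that, for some $C>0$,
\begin{equation}\label{eq:weight}
 \int_\Omega|z|^{2k}\omega\,dV\le(k+2)^{C(k+1)}\quad(k=0,1,\ldots).
\end{equation}
We write $\HH$ for the space of holomorphic functions in $L^2(\Omega,\omega\,dV)$. The main examples are the Fock space $F^2(\Cn)$, where $\omega=\pi^{-n}e^{-|z|^2}$, and the Bergman space of a bounded domain with any positive smooth integrable weight. For a bounded function $f$, the Toeplitz operator $T_f$ on $\HH$ is defined by
$$
 \langle T_fh,q\rangle=\int_\Omega fh\overline q\,\omega\,dV\quad(h,q\in\HH).
$$

The zero-product problem asks whether $T_fT_g$ can vanish when $f$ and $g$ do not. It is the first case of a more basic problem.

\begin{problem}\label{prob}
Which operators occur as products of Toeplitz operators, up to unitary equivalence? Which algebraic relations can Toeplitz operators satisfy?
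\end{problem}

On the Hardy space of the circle, Toeplitz operators are very rigid. Brown and Halmos \cite{BH} determined when two of them commute and excluded zero products of two nonzero factors. Aleman and Vukoti\'c \cite{AV} excluded zero products of any length. On Bergman spaces, results of this kind have been proved for restricted symbols. Harmonic symbols were treated by Ahern and \v Cu\v ckovi\'c \cite{AC}, Choe and Koo \cite{CK}, and Wang and Zhao \cite{WZ}. Le \cite{Le} showed that a product with nonzero symbols on the ball has infinite rank if all symbols but one are radial. The case of general bounded symbols on the ball is posed in \cite[Question 1.1]{WZ}.

On the Fock space, Bauer and Le \cite{BL} found a zero product of three factors with bounded radial symbols and asked about two factors. Qin \cite{Qin} answered this for $n\ge2$ with two Schwartz symbols. They are sums of Gaussians, and the product vanishes because of cancellations among products of unitary matrices.

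One restriction holds without any structural assumption on the symbol. It is the finite rank theorem of Luecking \cite{Lu}, extended to several variables in \cite{Choe,RS}. If a compactly supported measure on $\Cn$ has a moment matrix $(\int z^\alpha\overline z^\beta)_{\alpha,\beta}$ of finite rank, then its support is finite. Thus $T_f$ has infinite rank for every nonzero $f\in C_c^\infty(\Omega)$. We show that in several variables this restriction costs only one direct summand, and that the rest of the operator can be prescribed.

We write $\cong$ for simultaneous unitary equivalence, and $\oplus\,0$ for the addition of the zero operator on a separable space of infinite dimension. For $\kappa>0$, let $\Sk_\kappa$ be the class of compact operators $K$ on separable Hilbert spaces whose singular values satisfy
$$
 s_k(K)=O\bigl(\exp(-\kappa k^{1/n}\log k)\bigr).
$$
It contains all matrices. In the next three statements, $n\ge2$ and $U$ is any nonempty open subset of $\Omega$.

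\begin{theorem}\label{thm:main}
For every $m\ge1$ there is $\kappa>0$ with the following property. If $K_1,\ldots,K_m\in\Sk_\kappa$ act on the same space, then there are linearly independent $f_1,\ldots,f_m\in C_c^\infty(U)$ and operators $Z_1,\ldots,Z_m$ such that
$$
 (T_{f_1},\ldots,T_{f_m})\cong(K_1\oplus Z_1,\ldots,K_m\oplus Z_m),
 \qquad Z_iZ_j=0\quad(1\le i,j\le m).
$$
Moreover, one unitary gives $p(T_{f_1},\ldots,T_{f_m})\cong p(K_1,\ldots,K_m)\oplus0$ for all noncommutative polynomials $p$ without constant and linear terms.
\end{theorem}

\begin{corollary}\label{cor}
For $\kappa$ large enough, the following hold with nonzero symbols in $C_c^\infty(U)$.
\begin{enumerate}
\item[(a)] For every $K\in\Sk_\kappa$ there are $f,g$ with $T_fT_g\cong K\oplus0$.
\item[(b)] Every finite or infinite sequence of nonzero complex numbers with $\lambda_k=O(\exp(-\kappa k^{1/n}\log k))$ is the sequence of nonzero eigenvalues of some $T_f$, counted with algebraic multiplicity.
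\item[(c)] $T_f$ can be nilpotent of any order $k\ge2$, and $T_f^2$ can be an orthogonal projection of any finite rank.
\item[(d)] For any square matrices $X_1,\ldots,X_m\ne0$ of the same size, there are $T_{f_1},\ldots,T_{f_m}$ which, together with their adjoints, satisfy exactly the same homogeneous polynomial identities as the $X_i$ and their adjoints.
\end{enumerate}
\end{corollary}

On $F^2(\Cn)$ the decay in (a) and (b) is also necessary, with a smaller $\kappa$, by Proposition \ref{prop:sharp}. Up to that constant, (a) and (b) therefore describe all products and all spectra that come from compactly supported symbols. The zero-product problem, on the Fock space and on the ball alike, is the case $K=0$ of (a).

These results follow from a statement about real symbols, in which the shape of the additional summand is also prescribed.

\begin{theorem}\label{thm:real}
For every $m\ge1$ there is $\kappa>0$ such that the following are equivalent for Hermitian $r\times r$ matrices $A_1,\ldots,A_m$.
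\begin{enumerate}
\item[(i)] $A_1,\ldots,A_m$ are linearly independent.
\item[(ii)] For all self-adjoint $K_1,\ldots,K_m\in\Sk_\kappa$ on a common space, there are real $f_1,\ldots,f_m\in C_c^\infty(U)$ and a compact self-adjoint operator $D$ with
$$
 (T_{f_i})_{i=1}^m\cong\bigl(K_i\oplus(A_i\otimes D)\oplus0\bigr)_{i=1}^m.
$$
\end{enumerate}
\end{theorem}

The implication from (ii) to (i) is the finite rank theorem. The converse says that there is no other obstruction.

Approximate realization is classical, since Toeplitz operators approximate all compact operators in norm, see \cite{En}. Finite rank operators are realized exactly if sesquilinear forms are admitted as symbols \cite{RV}. Here the symbols are test functions and the identities are exact. In this respect the results are closer to the inverse spectral theory of Hankel operators \cite{MPT}.

The proof has two parts. In Section \ref{sec:mass} we replace the point mass by a smooth function so that the error has rank at most $d^{9/8}$ on the polynomials of degree $d$. Derivatives of such functions realize a given operator up to an error of small rank. When $n\ge2$, this rank is much smaller than the dimension of the space of polynomials. In Section \ref{sec:orth} we use this room to move all errors into mutually orthogonal subspaces.

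Two known ideas enter Section \ref{sec:mass}. One is the reduction of polynomials modulo $\partial+p'$, which is standard for exponential integrals, see \cite{HR}. The other is the solution of underdetermined linear systems by differential operators \cite[Section 2.3.8]{Gr}.

We use the following notation. The space of holomorphic polynomials of degree at most $d$ is $\PP_d$. The norm and inner product of the Hardy space $H^2$ of the unit polydisc carry the subscript $0$, so the monomials are orthonormal for them. For a polynomial $Q$, $\|Q\|_1$ is the sum of the moduli of its coefficients. The point mass at the origin is $\delta$. For a compactly supported distribution $u$, put
$$
 B_u(h,q)=u(h\overline q),\quad
 \NN(u)=\{h\in\C[z]:B_u(h,q)=0\text{ for all }q\in\C[z]\}.
$$
The form $B_u$ determines $u$, and it is Hermitian when $u$ is real. A \emph{holomorphic operator} is a finite sum $L=\sum c_\alpha\partial^\alpha$ with $c_\alpha\in\C[z]$. Given a second one, $L'=\sum c'_\beta\partial^\beta$, set
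$$
 u[L,L']=\sum_{\alpha,\beta}(-1)^{|\alpha|+|\beta|}\partial^\alpha\overline\partial^\beta
 \bigl(c_\alpha\overline{c'_\beta}\,u\bigr).
$$
Then $B_{u[L,L']}(h,q)=B_u(Lh,L'q)$ and $\overline{u[L,L']}=\overline u[L',L]$. Estimates of $C^k$ norms are meant for all integers $k\ge1$. We often use
\begin{equation}\label{eq:split}
 (x+y)^{x+y}\le(2x)^x(2y)^y\quad(x,y>0).
\end{equation}

\section{Approximate point masses}\label{sec:mass}

Until Proposition \ref{prop:mass} we work in one variable, and $C$ denotes absolute constants. Fix a smooth radial $\zeta\ge0$, supported in the unit disc, with $\int\zeta=1$, $0\le\widehat\zeta\le1$ and $\|\zeta\|_{C^k}\le(Ck^2)^k$. The convolution square of a Gevrey bump function has these properties. Write $\zeta_\tau(z)=\tau^{-2}\zeta(z/\tau)$.

\begin{lemma}\label{lem:moll}
There is an absolute constant $C_1\ge1$ such that for every integer $M\ge2$ there is a real smooth $\nu_M$, supported in $|z|\le1/M$, with $\|\nu_M\|_{C^k}\le(Mk)^{C_1k}$ and
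$$
 B_{u*\nu_M}(h,q)=B_u(h,q)\quad(h\in\PP_M,\ q\in\C[z])
$$
for all compactly supported distributions $u$.
\end{lemma}

\begin{proof}
Let $\tau=1/(M(M+1))$ and $\nu_M=\delta-(\delta-\zeta_\tau)^{*(M+1)}$. Then $0\le\widehat\nu_M\le(M+1)\widehat\zeta_\tau$, and Fourier inversion gives the $C^k$ bounds. The function $\nu_M$ is radial and $\widehat\nu_M(\xi)=1+O(|\xi|^{2M+2})$. Hence $\nu_M-\delta$ annihilates $z^k\overline z^l$ whenever $k\le M$. This gives the identity.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $X\ge k\ge8$. Let $u$ be smooth, with derivatives of order at most $k$ bounded by $X^k$ on $|z|\le2$. There are an integer $R\le CX^6$, depending only on $X$, and a polynomial $Q(z,\overline z)$ of degree at most $R$ such that $\|Q\|_1\le e^R$ and $|u-Q|\le e^{-k}$ on the unit disc.
\end{lemma}

\begin{proof}
Multiply $u$ by $\zeta_{1/2}*1_{\{|z|\le3/2\}}$. The Fourier transform of the product is bounded by $Y^k\min(1,|\xi|^{-k})$, where $Y=\lceil CX^3\rceil$ with $C$ large. In the inversion formula, the region $|\xi|>Y^2$ contributes $O(Y^{4-k})$. On $|\xi|\le Y^2$ we replace the exponential by its Taylor polynomial of degree $R=10Y^2$. On the unit disc this causes an error $O(Y^{k+4}e^{-R})$. The resulting polynomial has $\|Q\|_1=O(Y^{k+4}e^{Y^2})$.
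\end{proof}

In the next three statements, $\lambda\ge2$ is a fixed integer, $N$ is an integer that is sufficiently large in terms of $\lambda$, and
$$
 M=N^\lambda,\quad \tfrac14\le r\le\tfrac13,\quad r_j=r+j/N.
$$

\begin{lemma}\label{lem:moment}
Let $e$ be a Hermitian form on $\C[z]$ with $|e(z^k,z^l)|\le\varepsilon r_3^l$ whenever $k\le M$ and $k\le l$. There is a real measure $\sigma$ on $r_4\le|z|\le r_5$, of total variation at most $\varepsilon M^{CM}$, such that $B_\sigma(h,q)=e(h,q)$ for $h\in\PP_M$ and $q\in\C[z]$.
\end{lemma}

\begin{proof}
Choose $r_4=\rho_0<\cdots<\rho_M=r_5$ with equally spaced squares. The spacing is at least $M^{-3}$. For each $j\ge0$, solve
$$
 \sum_{i=0}^Mx_{i,j}\rho_i^{2k}=e(z^k,z^{k+j})\quad(0\le k\le M).
$$
Lagrange interpolation gives $|x_{i,j}|\le(2M^3)^M\varepsilon r_3^j$, and $x_{i,0}$ is real. Put $x_{i,-j}=\overline{x_{i,j}}$. On the circle $|z|=\rho_i$, let $\sigma$ have density $\sum_{j\in\mathbb Z}x_{i,j}\rho_i^{-|j|}(z/|z|)^j$ with respect to normalized arc length. Then $\sigma$ is real and $B_\sigma(z^k,z^l)=e(z^k,z^l)$ whenever $\min(k,l)\le M$. The bound follows from $\sum_{j\ge0}(r_3/r_4)^j\le N$.
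\end{proof}

We now introduce an oscillating cutoff. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $|z|\le r_1$, $\chi=0$ on $|z|\ge r_2$ and $\|\chi\|_{C^k}\le(CNk^2)^k$. Set
$$
 p(z)=e^N(z/r_1)^{N^4},\quad \theta=\chi\cos(2\operatorname{Im}p),\quad
 \Phi(z)=\pi^{-1}\log|z|^2.
$$
Then $\partial\overline\partial\Phi=\delta$, and $|p|\le e^{N-N^3}$ on $|z|\le r$. So $\theta$ is very close to $1$ on this disc. Nevertheless it nearly annihilates most polynomials.

\begin{lemma}\label{lem:osc}
There is a subspace $\mathcal U\subset\C[z]$ of codimension at most $4N^4$ such that, for $h\in\mathcal U\cap\PP_{3M}$ and $q\in\C[z]$,
$$
 |B_\theta(h,q)|+|B_{\Phi\theta}(h,q)|\le e^{-2M^2}\|h\|_1\max_{|z|\le r_2}|q|.
$$
\end{lemma}

\begin{proof}
Put $\nabla_\pm=\partial\pm p'$ and $e_\pm=e^{\pm(p-\overline p)}$, so that $|e_\pm|=1$ and $\theta=\chi(e_++e_-)/2$. Each $\nabla_\pm$ raises degrees by exactly $N^4-1$. Hence
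$$
 \mathcal U=\nabla_+z\nabla_+\C[z]\cap\nabla_-z\nabla_-\C[z]
$$
has codimension at most $4N^4$.

Fix a sign, and write $h=\nabla_\pm h_1$ and $h_1=z\nabla_\pm h_2$. On $\PP_{3M}$ we have $\|\nabla_\pm g\|_1\ge(e^N-3M)\|g\|_1$, so $\|h_2\|_1\le\|h_1\|_1\le\|h\|_1$. Since $\partial(g\overline qe_\pm)=(\nabla_\pm g)\overline qe_\pm$ and $\partial\Phi=1/(\pi z)$, integration by parts gives
\begin{align*}
 \int h\overline qe_\pm\chi&=-\int h_1(\partial\chi)\overline qe_\pm,\\
 \int h\overline qe_\pm\Phi\chi&=-\int\bigl(\Phi h_1-\pi^{-1}h_2\bigr)(\partial\chi)\overline qe_\pm.
\end{align*}
Both right sides have the form $\int\eta\overline qe_\pm$ with $\eta$ smooth and supported in $r_1\le|z|\le r_2$. On this annulus, for $k\le\ell:=M^2$ and $X=M^C$,
$$
 |\partial^k\eta|\le X^{k+1}\|h\|_1,\quad |\partial^k(1/p')|\le e^{-N}X^k.
$$
A further integration by parts replaces $\eta$ by $\mp\partial(\eta/p')$ and does not affect $\overline q$. After $\ell$ such steps, $\eta$ has been replaced by at most $(\ell+1)!$ terms, each bounded by $e^{-N\ell}X^{\ell+1}\|h\|_1$. Since $(\ell+1)Xe^{-N}\le e^{-3}$ for large $N$, the estimate follows.
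\end{proof}

The next proposition is the inductive step. It enlarges an exact kernel without losing any of it.

\begin{proposition}\label{prop:step}
There is an absolute constant $C_0$ such that the following holds for $\lambda\ge C_0$ and large $N$. Let $a$ be real, smooth and supported in $|z|\le r$, with $\|a\|_{C^k}\le(Nk)^{2C_1k}$. Let $\VV$ be a subspace with $1\in\VV\subset\PP_N\cap\NN(a-\delta)$. Then there are a real smooth $a'$, supported in $|z|\le r_6$, and a subspace $\VV'$ such that
$$
 \|a'-a\|_{C^k}\le e^{-N}(Mk)^{2C_1k},\quad
 \VV\subset\VV'\subset\PP_M\cap\NN(a'-\delta),
$$
and $\VV'$ has codimension at most $N^{C_0}$ in $\PP_M$.
\end{proposition}

\begin{proof}
Write $g=a-\delta$.

\emph{Step 1. A representation of $g$ that displays its kernel.}
Choose a basis $v_1=1,v_2,\ldots$ of $\VV$ that is orthonormal in $H^2$. Then $v_i(0)=0$ for $i\ge2$. By Taylor's formula, the operator
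$$
 \sum_{j=k}^N\binom jk(-z)^{j-k}\frac{\partial^j}{j!}
$$
sends $h\in\PP_N$ to the constant $\langle h,z^k\rangle_0$. Linear combinations of these operators give holomorphic operators $\Lambda_i$, $i\ge2$, with $\Lambda_ih=\langle h,v_i\rangle_0$ on $\PP_N$. Put
$$
 \Lambda_1=1-\sum_{i\ge2}v_i\Lambda_i,\quad L_i=\partial\Lambda_i.
$$
Then $\sum_iv_i\Lambda_i=1$, and $L_i\VV=0$ for every $i$. Each $L_i$ has order at most $N+1$. Its coefficients have degree at most $2N$ and $\|\cdot\|_1$ norm at most $C^N$.

Let $u_{il}=\Phi*(v_i\overline{v_l}g)$. Since $g$ is real and $\VV\subset\NN(g)$, the distribution $v_i\overline{v_l}g$ annihilates all $z^k$ and $\overline z^k$. Expanding the logarithm shows that $u_{il}$ vanishes for $|z|>r$. From $\partial\overline\partial u_{il}=v_i\overline{v_l}g$ we obtain
$$
 B_g(h,q)=\sum_{i,l}(v_i\overline{v_l}g)\bigl(\Lambda_ih\,\overline{\Lambda_lq}\bigr)
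 =\sum_{i,l}\int u_{il}\,L_ih\,\overline{L_lq}.
$$
Thus $g=\sum_{i,l}u_{il}[L_i,L_l]$.

\emph{Step 2. Insertion of the oscillating cutoff.}
Let $\epsilon_{il}$ be $1$ if $i=l=1$ and $0$ otherwise. Then $u_{il}=\Phi*(v_i\overline{v_l}a)-\epsilon_{il}\Phi$. On $|z|\le2$, the first term has derivatives of order at most $k$ bounded by $(Nk)^{Ck}$. Lemma \ref{lem:poly} with $k=N^2$ approximates it within $e^{-N^2}$ by a polynomial $Q_{il}$ of degree at most $R\le N^C$, with $\|Q_{il}\|_1\le e^R$. We may assume that $Q_{li}=\overline{Q_{il}}$. Define
$$
 \psi_{il}=(Q_{il}-\epsilon_{il}\Phi)\theta,\quad
 g^\sharp=\sum_{i,l}\psi_{il}[L_i,L_l].
$$
The distribution $g^\sharp$ is real and supported in $|z|\le r_2$, and $\VV\subset\NN(g^\sharp)$. Because $u_{il}$ is supported where $|p|\le e^{N-N^3}$, we have $\|\psi_{il}-u_{il}\|_{L^1}\le4e^{-N^2}$. Therefore, for smooth $\phi$,
\begin{equation}\label{eq:close}
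 |(g^\sharp-g)(\phi)|\le C^Ne^{-N^2}\|\phi\|_{C^{2N+2}}.
\end{equation}

\emph{Step 3. An approximate kernel.}
Let $\mathcal W$ consist of those $h\in\PP_M$ for which $z^tL_ih\in\mathcal U$ for all $i$ and all $0\le t\le R$. Its codimension in $\PP_M$ is at most
$$
 4N^4(N+1)(R+1)\le N^{C_0}.
$$
This defines $C_0$. For $\lambda\ge C_0$ we have $R\le M$ and $z^tL_ih\in\PP_{3M}$.

Write $B=B_{g^\sharp}$, and define
$$
 S:(\PP_M,\|\cdot\|_0)\to\ell^2,\quad Sh=\bigl(r_3^{-j}B(h,z^j)\bigr)_{j\ge0}.
$$
For $h\in\PP_M$ we have
$$
 \|L_ih\|_1\le M^{CN}\|h\|_0,\quad
 \max_{|z|\le r_2}|L_lz^j|\le C^N(j+1)^{N+1}r_2^j,
$$
and $\sum_j(j+1)^{N+1}(r_2/r_3)^j\le N^{CN}$. Expand each $Q_{il}$ in monomials and apply Lemma \ref{lem:osc}. This gives
$$
 \|Sh\|\le e^{-2M^2+M}M^{CN}\|h\|_0\le e^{-M^2}\|h\|_0\quad(h\in\mathcal W).
$$
Let $\VV'$ be the span of the eigenvectors of $S^*S$ with eigenvalue at most $e^{-2M^2}$. The minimax principle gives $\dim\VV'\ge\dim\mathcal W$. Moreover $\VV\subset\ker S\subset\VV'$.

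\emph{Step 4. Correction and smoothing.}
Let $\Pi$ be the orthogonal projection of $H^2$ onto $\VV'$, and set
$$
 e(h,q)=B(\Pi h,q)+B(h,\Pi q)-B(\Pi h,\Pi q).
$$
This form is Hermitian and equals $B(h,q)$ for $h\in\VV'$. Let $k\le M$ and $k\le l$. The first term of $e(z^k,z^l)$ is bounded by $e^{-M^2}r_3^l$. The other two are bounded by $e^{-M^2}$ and vanish for $l>M$. So Lemma \ref{lem:moment} applies with $\varepsilon=3\cdot4^Me^{-M^2}$ and gives a measure $\sigma$ of total variation at most $e^{-M^2/2}$. Put
$$
 a'=a+(g^\sharp-g-\sigma)*\nu_M.
$$
This function is real, smooth and supported in $|z|\le r_6$. For $h\in\VV'$, Lemma \ref{lem:moll} gives $B_{a'-\delta}(h,q)=B(h,q)-e(h,q)=0$. Finally, by \eqref{eq:close} and \eqref{eq:split},
$$
 \|a'-a\|_{C^k}\le C^Ne^{-N^2}\|\nu_M\|_{C^{k+2N+2}}
 \le M^{CN}e^{-N^2}(2Mk)^{C_1k}.
$$
For large $N$, this is at most $e^{-N}(Mk)^{2C_1k}$.
\end{proof}

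Iteration produces a function whose form has small rank on long ranges of degrees, separated by short ranges where we have no information. In several variables we stagger the short ranges.

\begin{proposition}\label{prop:mass}
There are $s$ and $N_*$, depending only on $n$, with the following property. For each integer $N\ge N_*$ there is a real $\mu_N\in C_c^\infty(\Cn)$, supported in the closed polydisc of radius $1/3$, such that
$$
 \|\mu_N\|_{C^k}\le(Nk)^{sk},\quad \PP_N\subset\NN(\mu_N-\delta),
$$
and $\PP_d\cap\NN(\mu_N-\delta)$ has codimension at most $d^{9/8}$ in $\PP_d$ for every $d$.
\end{proposition}

\begin{proof}
Fix an integer $b>8nC_0$. Let $\lambda=b^n$ and $x_t=N^{b^t}$ for $t\ge0$. For each $i\in\{0,\ldots,n-1\}$, start in one variable with $a=\nu_{x_i}$, $\VV=\PP_{x_i}$ and $r=1/4$. Apply Proposition \ref{prop:step} successively, with $x_i,x_{i+n},x_{i+2n},\ldots$ in place of $N$. The bound on $a'-a$ gives $\|a'\|_{C^k}\le(Mk)^{2C_1k}$, as the next step requires. The radii stay below $1/3$ when $N$ is large.

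Since $\sum_{x\ge1}e^{-x}x^y\le(Cy)^y$ for $y\ge1$, the functions converge in $C^\infty$ to a limit $a_i$ with $\|a_i\|_{C^k}\le(Nk)^{s'k}$, where $s'$ depends only on $n$. The subspaces increase, so all of them lie in $\NN(a_i-\delta)$. In particular, $\PP_{x_i}\subset\NN(a_i-\delta)$.

Set $\mu_N(z)=a_0(z_1)\cdots a_{n-1}(z_n)$. The first two assertions follow at once, and so does the last one for $d\le N$. Suppose that $x_t<d\le x_{t+1}$. If $i\not\equiv t\pmod n$, then either $d\le x_i$, or $x_{t'}<d\le x_{t'+n}$ for some $t'\le t-1$ congruent to $i$. In both cases $\PP_d\cap\NN(a_i-\delta)$ has codimension at most $d^{C_0/b}$ in $\PP_d$. Hence $h\mapsto B_{a_i}(h,\cdot)$ has rank at most $d^{C_0/b}+1$ on $\PP_d$. For the remaining $i$, the rank is at most $d+1$. Ranks multiply under tensor products, and $B_\delta$ has rank one. The required codimension is therefore at most
\[
 (d+1)(d^{C_0/b}+1)^{n-1}+1\le d^{9/8}.\qedhere
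\]
\end{proof}

\section{Orthogonalization of the errors}\label{sec:orth}

From now on $n\ge2$. An affine change of variables preserves \eqref{eq:weight}, so we may assume that $U$ contains the closed polydisc of radius $7$ about the origin. On this polydisc, $|h|\le C\|h\|$ for $h\in\HH$.

The functionals $h\mapsto\partial^\alpha h(0)$ are linearly independent, since $\HH$ contains the polynomials. Order them by increasing $|\alpha|$ and apply the Gram--Schmidt process to their representing vectors. This gives an orthonormal sequence $e_1,e_2,\ldots$ in $\HH$. Put
$$
 \HH_t=\operatorname{span}(e_1,\ldots,e_t),\quad d_t=\lceil nt^{1/n}\rceil.
$$
Since $\dim\PP_{d_t}\ge t$, a vector $w\in\HH_t$ represents a combination of derivatives of order at most $d_t$. Thus
$$
 E_w=\sum_\alpha\frac{\langle z^\alpha,w\rangle}{\alpha!}\partial^\alpha
$$
has order at most $d_t$ and satisfies $(E_wh)(0)=\langle h,w\rangle$. By \eqref{eq:weight},
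\begin{equation}\label{eq:Ew}
 \sum_\alpha|\langle z^\alpha,w\rangle|\le d_t^{\gamma d_t}\|w\|\quad(w\in\HH_t),
\end{equation}
where $\gamma$ depends only on $\HH$ and $U$. We abbreviate $E_{e_k}$ to $E_k$.

Let $t_0$ be a large integer. For $t\ge1$, let $N_t=2^{j_t}$ be the least power of $2$ that is at least $(t+t_0)^8$. We may assume that $N_t\ge\max(d_t,N_*)$. Define
$$
 \NN_t=\{h\in\C[z]:E_kh\in\NN(\mu_{N_t}-\delta)\text{ for all }k\le t\}.
$$
This space contains $\PP_{N_t}$. Let $\mathcal Q_j$ be the span of the monomials with $2^j<|\alpha|\le2^{j+1}$. In $H^2$, set
$$
 \MM_{t,j}=\mathcal Q_j\ominus(\mathcal Q_j\cap\NN_t),\quad
 \MM_t=\bigoplus_{j\ge j_t}\MM_{t,j},
$$
and let $\Pi_t$ be the orthogonal projection onto $\MM_t$. Proposition \ref{prop:mass} and the definitions give
\begin{equation}\label{eq:thin}
 \dim\MM_{t,j}\le t\,2^{9(j+1)/8},\quad \MM_t^\perp\subset\overline{\NN_t},
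\end{equation}
where the bar denotes closure in $H^2$. Finally, put $m_j=\lceil2^{7j/8}\rceil$.

\begin{proposition}\label{prop:orth}
Let $\xi_1,\ldots,\xi_m$ be unit vectors in $\C^r$, with coordinates $\xi_{\nu,a}$, and let $t_0$ be sufficiently large. There are vectors $y_k\in\HH_{3k}$, $k\ge1$, and bounded operators $L_\tau:\HH\to H^2$, indexed by $\tau=(t,\nu,a)$ with $t\ge1$, $\nu\le m$ and $a\le r$, that have the following properties.
\begin{enumerate}
\item[(a)] $L_\tau h=\xi_{\nu,a}h+\sum_{j\ge j_t}L_{\tau,j}h$, with convergence in $H^2$. Here $L_{\tau,j}$ is a holomorphic operator of order at most $2m_j$. Its coefficients vanish at the origin to order greater than $2^j$, and the sum of their suprema on the polydisc of radius $1/2$ is at most $C\exp(-2^j/3)$.
\item[(b)] The map
$$
 h\mapsto\bigl((\langle h,y_k\rangle)_k,\ (\Pi_tL_\tau h)_\tau\bigr)
$$
is a coisometry of $\HH$ onto $\ell^2\oplus\bigoplus_\tau\MM_t$, and its kernel has infinite dimension.
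\end{enumerate}
\end{proposition}

\begin{proof}
The constants in this proof do not depend on $t_0$. Every $j$ that occurs satisfies $2^j\ge t_0^8$, so we may treat $j$ as large.

\emph{Step 1. Counting.}
For each $\tau=(t,\nu,a)$, take an orthonormal basis $(\varphi_\iota)_{\iota\in\JJ_\tau}$ of $\MM_t$ with $\varphi_\iota\in\MM_{t,j(\iota)}$. Let $\JJ$ be the disjoint union of the sets $\JJ_\tau$. If $j_t\le j$, then $t\le2^{j/8}$. By \eqref{eq:thin}, at most $C2^{11j/8}$ indices have $j(\iota)\le j$.

List $\JJ$ in order of increasing $j(\iota)$, and put $\pi(\iota)=3l+1$ if $\iota$ is the $l$th index. For positive integers $k$ put $\pi(k)=3k$. Then $\pi$ is injective on $\mathcal I=\mathbb N\sqcup\JJ$, and we order $\mathcal I$ by it. For $\iota\in\JJ$ and $j=j(\iota)$, we have $\pi(\iota)\le2^{3j/2}$. Since $n\ge2$,
\begin{equation}\label{eq:room}
 d_{\pi(\iota)}\log d_{\pi(\iota)}\le Cj2^{3j/4}=o(m_j).
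\end{equation}

\emph{Step 2. The operators.}
Let $\Theta_j=\sum_{|\alpha|\le m_j}(-z)^\alpha\partial^\alpha/\alpha!$. Then $\Theta_j1=1$, and
$$
 \Theta_jz^\beta=\sum_{l=0}^{m_j}(-1)^l\binom{|\beta|}lz^\beta
 =(-1)^{m_j}\binom{|\beta|-1}{m_j}z^\beta\quad(\beta\ne0).
$$
The last coefficient vanishes for $|\beta|\le m_j$, and its modulus is at most $2^{|\beta|}$.

Let $\iota\in\JJ$, $j=j(\iota)$, $d=d_{\pi(\iota)}$ and $w\in\HH_{\pi(\iota)}$. By Cauchy's estimates and \eqref{eq:Ew}, we have $|E_wh|\le Cd^{\gamma d}\|w\|\|h\|$ on the polydisc of radius $6$. Consequently,
$$
 R_\iota(w)h:=\varphi_\iota\bigl(\Theta_jE_wh-\langle h,w\rangle\bigr)
 =\sum_{|\beta|>m_j}c_\beta(h)z^\beta\varphi_\iota,
$$
where the functionals $c_\beta$ have norm at most $Cd^{\gamma d}3^{-|\beta|}\|w\|$. Since $\|z^\beta\varphi_\iota\|_0=1$, it follows from \eqref{eq:room} that $R_\iota(w):\HH\to H^2$ has trace norm
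\begin{equation}\label{eq:R}
 \|R_\iota(w)\|_{\rm tr}\le e^{-m_j/2}\|w\|.
\end{equation}

Let $W_0:\ell^2(\mathcal I)\to\HH$ be the isometry that sends the $\iota$th basis vector to $e_{\pi(\iota)}$. Our unknown is an upper triangular operator $X$ on $\ell^2(\mathcal I)$ with Hilbert--Schmidt norm $\|X\|_{\rm HS}\le1/10$. Put $W=W_0(1+X)$, and let $w_\iota$ be the $\iota$th column of $W$. Triangularity gives $w_\iota\in\HH_{\pi(\iota)}$, and clearly $\|w_\iota\|\le2$. Define
$$
 y_k=w_k,\quad
 L_{\tau,j}=\sum_{\iota\in\JJ_\tau,\ j(\iota)=j}\varphi_\iota\Theta_jE_{w_\iota}.
$$
The series in (a) then equals
\begin{equation}\label{eq:L}
 L_\tau h=\sum_{\iota\in\JJ_\tau}\langle h,w_\iota\rangle\varphi_\iota
 +\Bigl(\xi_{\nu,a}h+\sum_{\iota\in\JJ_\tau}R_\iota(w_\iota)h\Bigr).
\end{equation}
It converges in $H^2$, by \eqref{eq:R} and the boundedness of $W$.

Each $\varphi_\iota$ is a unit vector of $H^2$ that vanishes to order greater than $2^j$. Hence $|\varphi_\iota|\le C(2/3)^{2^j}$ on the polydisc of radius $1/2$. The coefficients of $\Theta_j$ have suprema with sum at most $e^n$ there. Together with \eqref{eq:Ew}, \eqref{eq:room} and $\log(3/2)>1/3$, this proves (a) for every admissible $X$.

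\emph{Step 3. The choice of $X$.}
Identify $\ell^2\oplus\bigoplus_\tau\MM_t$ with $\ell^2(\mathcal I)$. By \eqref{eq:L}, the map in (b) is $Y^*$, where $Y=W+\Xi(X)$. The $\ell^2$ component of $\Xi(X)^*h$ is zero, and its $\tau$ component is $\Pi_t$ applied to the bracket in \eqref{eq:L}.

The map $h\mapsto\Pi_th$ from $\HH$ to $H^2$ has trace norm at most $C\sum_{|\beta|>N_t}7^{-|\beta|}$. Sum this bound over $\tau$, and sum \eqref{eq:R} over $\iota$. Since $R_\iota(w)$ is real linear in $w$, we get
$$
 \|\Xi(X)\|_{\rm HS}\le\eta,\quad
 \|\Xi(X)-\Xi(X')\|_{\rm HS}\le\eta\|X-X'\|_{\rm HS},
$$
where $\eta\to0$ as $t_0\to\infty$. The equation $Y^*Y=1$ reads
$$
 X+X^*=-\Psi(X),\quad \Psi(X)=X^*X+W^*\Xi+\Xi^*W+\Xi^*\Xi.
$$
For a self-adjoint Hilbert--Schmidt matrix $\Psi$, let $\mathcal T\Psi$ be its strictly upper triangular part plus half its diagonal. Then $\mathcal T\Psi+(\mathcal T\Psi)^*=\Psi$ and $\|\mathcal T\Psi\|_{\rm HS}\le\|\Psi\|_{\rm HS}$. On the admissible $X$, the map $X\mapsto-\mathcal T\Psi(X)$ is bounded by $1/100+O(\eta)$ and has Lipschitz constant $1/5+O(\eta)$. For large $t_0$ it has a fixed point, and then $Y$ is an isometry.

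Finally, $1-W_0W_0^*$ has infinite rank and $Y-W_0$ is compact. So the projection $1-YY^*$ has infinite rank. This proves (b).
\end{proof}

\section{Proof of Theorem \ref{thm:real}}

Suppose that (i) fails, so that $\sum c_iA_i=0$ for a nonzero real vector $c$. Take $K_i=c_iP$, with $P$ a projection of rank one. If (ii) held, the Toeplitz operator with symbol $\sum c_if_i$ would have rank one. This contradicts the finite rank theorem. For the rest of the section we assume (i).

The vectors $(\langle A_i\xi,\xi\rangle)_{i=1}^m$, $\xi\in\C^r$, span $\mathbb R^m$, because no nontrivial real combination of the $A_i$ has zero quadratic form. Choose unit vectors $\xi_1,\ldots,\xi_m$ for which the matrix $(\langle A_i\xi_\nu,\xi_\nu\rangle)_{i,\nu}$ is invertible. Apply Proposition \ref{prop:orth} to them, and fix $t_0$.

We first place the operators $K_i$ in $\HH$. Let $S=(\sum K_i^2)^{1/2}$. Adding or removing a common zero summand does not affect (ii). So we may assume that the $K_i$ act on $\ell^2$ and that $S$ is diagonal, with entries $\sigma_1\ge\sigma_2\ge\cdots$. The minimax principle gives $\sigma_{m(k-1)+1}\le\sqrt m\max_is_k(K_i)$.

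Let $V:\ell^2\to\HH$ be the isometry with columns $y_k$. Since $y_k\in\HH_{3k}$, the vector $V^*e_t$ is supported on the indices $k\ge t/3$. Also $\|K_ix\|\le\|Sx\|$ for all $x$. Hence
$$
 \|VK_iV^*e_t\|\le\sigma_{\lceil t/3\rceil}=O\bigl(d_t^{-c\kappa d_t}\bigr),
$$
where $c>0$ depends only on $m$ and $n$. Define self-adjoint operators $G_\nu$ by solving
\begin{equation}\label{eq:G}
 VK_iV^*=\sum_{\nu=1}^m\langle A_i\xi_\nu,\xi_\nu\rangle G_\nu.
\end{equation}
They obey the same estimate. Now set
$$
 F_{t,\nu}=\sum_{\max(k,l)=t}\langle G_\nu e_k,e_l\rangle\,\mu_{N_t}[E_k,E_l].
$$
These are real smooth functions supported in the closed polydisc of radius $1/3$.

\begin{lemma}\label{lem:F}
If $\kappa$ is large in terms of $\HH$, $U$ and $m$, then
\begin{equation}\label{eq:Fbound}
 \|F_{t,\nu}\|_{C^k}\le Ce^{-d_t}(2N_tk)^{sk},
\end{equation}
with $C$ independent of $t$ and $k$. Moreover, there are compact self-adjoint operators $D_{t,\nu}$ on $\MM_t$, whose norms tend to zero as $t\to\infty$, such that for $h,q\in H^2$,
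\begin{equation}\label{eq:Fform}
\begin{aligned}
 B_{F_{t,\nu}}(h,q)&=\sum_{\max(k,l)=t}\langle G_\nu e_k,e_l\rangle(E_kh)(0)\overline{(E_lq)(0)}\\
 &\quad+\langle D_{t,\nu}\Pi_th,\Pi_tq\rangle_0.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Proposition \ref{prop:mass}, \eqref{eq:Ew} and \eqref{eq:split} give
$$
 \|F_{t,\nu}\|_{C^k}\le Ct\,d_t^{(2\gamma-c\kappa)d_t}(4N_td_t)^{2sd_t}(2N_tk)^{sk}.
$$
For large $t$ we have $4N_td_t\le d_t^{9n}$. So \eqref{eq:Fbound} holds if $c\kappa\ge2\gamma+18ns+1$.

The difference between the left side of \eqref{eq:Fform} and the sum on the right is
$$
 \Gamma(h,q)=\sum_{\max(k,l)=t}\langle G_\nu e_k,e_l\rangle B_{\mu_{N_t}-\delta}(E_kh,E_lq).
$$
This is a bounded Hermitian form on $H^2$, and it vanishes for $h\in\NN_t$. By \eqref{eq:thin}, $\Gamma(h,q)=\Gamma(\Pi_th,\Pi_tq)$. Let $D_{t,\nu}$ represent $\Gamma$ on $\MM_t$. Functions in $\MM_t$ vanish to order greater than $d_t$, so $\Gamma=B_{F_{t,\nu}}$ on $\MM_t$. Restriction from $H^2$ to $L^2$ of the polydisc of radius $1/3$ is compact. Hence $D_{t,\nu}$ is compact and $\|D_{t,\nu}\|\le C\|F_{t,\nu}\|_\infty$. This tends to zero by \eqref{eq:Fbound}.
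\end{proof}

We can now define the symbols. For $\tau=(t,\nu,a)$, let $L_{\tau,0}$ be multiplication by $\xi_{\nu,a}$, and let $L_{\tau,j}=0$ for $0<j<j_t$. Put
\begin{equation}\label{eq:symbol}
 F_i=\sum_{t\ge1}\sum_{\nu=1}^m\sum_{a,b=1}^r(A_i)_{ba}\sum_{j,j'\ge0}
 F_{t,\nu}\bigl[L_{(t,\nu,a),j},L_{(t,\nu,b),j'}\bigr].
\end{equation}

\begin{lemma}\label{lem:conv}
The series \eqref{eq:symbol} converges absolutely in every $C^k$, and its sum is a real function in $C_c^\infty(U)$.
\end{lemma}

\begin{proof}
The terms with $j=j'=0$ are summable by \eqref{eq:Fbound}, since $N_t$ grows polynomially in $t$. For any other nonzero term, let $J=\max(j,j')\ge j_t$ and $\ell=k+4m_J$. Leibniz's rule, Cauchy's estimates and Proposition \ref{prop:orth}(a) bound its $C^k$ norm by
$$
 C\exp(-2^J/3)(C\ell)^\ell\|F_{t,\nu}\|_{C^\ell}.
$$
We have $N_t\le2^J$ and $Jm_J=o(2^J)$. By \eqref{eq:Fbound}, the bound is at most $C_ke^{-d_t}\exp(-2^J/4)$, which is summable over $t,j,j'$. All terms are supported in the closed polydisc of radius $1/3$. Complex conjugation exchanges $(a,j)$ with $(b,j')$, because $A_i$ is Hermitian. So the sum is real.
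\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
It remains to verify (ii) for $f_i=F_i/\omega$. For $h,q\in\HH$,
$$
 \langle T_{f_i}h,q\rangle=\sum_{t,\nu}\sum_{a,b}(A_i)_{ba}
 B_{F_{t,\nu}}\bigl(L_{(t,\nu,a)}h,L_{(t,\nu,b)}q\bigr).
$$
We substitute \eqref{eq:Fform}. The function $L_{(t,\nu,a)}h-\xi_{\nu,a}h$ vanishes at the origin to order greater than $N_t\ge d_t$. Therefore
$$
 \bigl(E_kL_{(t,\nu,a)}h\bigr)(0)=\xi_{\nu,a}\langle h,e_k\rangle\quad(k\le t).
$$
Also $\sum_{a,b}(A_i)_{ba}\xi_{\nu,a}\overline{\xi_{\nu,b}}=\langle A_i\xi_\nu,\xi_\nu\rangle$. By \eqref{eq:G}, the first terms of \eqref{eq:Fform} add up to $\langle VK_iV^*h,q\rangle$. Thus
\begin{align*}
 \langle T_{f_i}h,q\rangle&=\langle K_iV^*h,V^*q\rangle\\
 &\quad+\sum_{t,\nu}\sum_{a,b}(A_i)_{ba}
 \bigl\langle D_{t,\nu}\Pi_tL_{(t,\nu,a)}h,\Pi_tL_{(t,\nu,b)}q\bigr\rangle_0.
\end{align*}
The operator $D=\bigoplus_{t,\nu}D_{t,\nu}$ is compact and self-adjoint. Identify $\bigoplus_\tau\MM_t$ with $\C^r\otimes\bigoplus_{t,\nu}\MM_t$, and let $Y^*$ be the coisometry of Proposition \ref{prop:orth}(b). The last identity says that
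$$
 T_{f_i}=Y\bigl(K_i\oplus(A_i\otimes D)\bigr)Y^*\quad(1\le i\le m).
$$
Since $Y$ is an isometry whose range has infinite codimension, (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J_i$, $1\le i\le m$, be the matrix of size $m+1$ whose only nonzero entry is a $1$ in position $(m+1,i)$. Then $J_iJ_j=0$ for all $i,j$. The $2m$ Hermitian matrices $\operatorname{Re}J_i$ and $\operatorname{Im}J_i$ are linearly independent. Apply Theorem \ref{thm:real} to these matrices and to the real and imaginary parts of the operators $K_i\oplus J_i$. These parts have the required decay if $\kappa$ is large enough. Recombining them gives $f_i\in C_c^\infty(U)$ with
$$
 (T_{f_i})_i\cong(K_i\oplus Z_i)_i,\quad Z_i=J_i\oplus(J_i\otimes D)\oplus0.
$$
Clearly $Z_iZ_j=0$, which also gives the assertion about polynomials. The $f_i$ are linearly independent because the $J_i$ are.
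\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), take the polar decomposition $K=W|K|$. Apply Theorem \ref{thm:main} to $W|K|^{1/2}$ and $|K|^{1/2}$, which belong to $\Sk_{\kappa/2}$. For (b), apply it to the diagonal operator with entries $\lambda_k$, and note that $Z_1$ has spectrum $\{0\}$. For (c), apply it to a nilpotent Jordan block and to an identity matrix.

For (d), let $(A_l)$ be a real basis of the span of the matrices $\operatorname{Re}X_i$ and $\operatorname{Im}X_i$. Apply Theorem \ref{thm:real} with $K_l=A_l$ and take linear combinations. This gives $(T_{f_i})_i\cong((X_i\otimes D')\oplus0)_i$, where $D'=1\oplus D$ is self-adjoint and nonzero. Let $p$ be a homogeneous polynomial of degree $k\ge1$ in the variables and their adjoints. Its value at $(T_{f_i})$ is equivalent to $(p(X)\otimes D'^k)\oplus0$, which vanishes exactly when $p(X)$ does.
\end{proof}

We finish with the elementary upper bound which shows that the rate cannot be improved on the Fock space.

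\begin{proposition}\label{prop:sharp}
Let $f$ be bounded with compact support. On $F^2(\Cn)$, the operator $T_f$, its direct summands and its products with bounded operators belong to $\Sk_{1/(3n)}$. Its eigenvalues, ordered by decreasing modulus, are $O(\exp(-ck^{1/n}\log k))$ with $c=c(n)>0$.
\end{proposition}

\begin{proof}
If $h\perp\PP_d$, then $|h(z)|^2\le\|h\|^2\sum_{l>d}|z|^{2l}/l!$. Hence $\|T_fh\|\le C^{d+1}(d!)^{-1/2}\|h\|$. Since $\dim\PP_d\le(d+1)^n$, Stirling's formula gives $T_f\in\Sk_{1/(3n)}$. This property passes to summands and products. The last assertion follows from Weyl's inequality $|\lambda_k|^k\le s_1(T_f)\cdots s_k(T_f)$.
\end{proof}

\section{Concluding remarks}

The hypothesis $n\ge2$ enters through \eqref{eq:room}. The errors of degree about $d$ span fewer than $d^{3/2}$ dimensions, so they can be separated with derivatives of order $O(d^{3/4})$. In one variable there is no such saving. Our results therefore do not cover $F^2(\C)$ or the Bergman space of the disc. They also do not cover the Hardy space of the sphere, where $u\mapsto u[L,L']$ does not preserve the class of symbols.

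\begin{question}
Does Theorem \ref{thm:main} hold for $n=1$?
\end{question}

By the finite rank theorem, the summand $A_i\otimes D$ in Theorem \ref{thm:real} cannot be omitted if some real combination of the $K_i$ has finite nonzero rank. We do not know how often it is needed otherwise.

\begin{question}
For $n\ge2$, which operators $K$ of infinite rank satisfy $K\oplus0\cong T_f$ for some $f\in C_c^\infty(\Omega)$?
\end{question}

\end{document}
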